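# Convergence to a single hydrostatic state, and generic stable stratification, for large buoyancy-driven flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an incompressible viscous fluid whose density is transported without diffusion in a potential force field. We prove that the density of every finite-energy weak solution converges weakly to a single hydrostatic state. The result holds in two and three dimensions and allows large data, vacuum and variable viscosity. It requires one geometric condition, which holds for gravity in every simply connected Lipschitz domain. The same proof covers nonhomogeneous nematic liquid crystals and the Boussinesq, Stokes–transport and porous media equations. For the two-dimensional Navier–Stokes and Boussinesq systems we also prove that the limit is stably stratified for generic data of any size.

## 1. Introduction and results

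Consider the inhomogeneous Navier–Stokes equations
$$
\begin{gathered}
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\\
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\operatorname{div}(2\mu Du)+\nabla p=\rho\nabla\phi+f,
\end{gathered}\tag{1.1}
$$
where $Du$ is the symmetric gradient. The main case is gravity, $\phi=-x_n$, with $f=0$.

A bounded function $\rho$ is *hydrostatic* if $\rho\nabla\phi$ is a gradient. One expects the fluid to settle to a hydrostatic state, typically with heavier fluid below lighter fluid. However, the hydrostatic states form an infinite-dimensional continuum. The energy law makes $u$ square integrable in time but not integrable, so it does not by itself prevent $\rho(t)$ from drifting along this continuum forever.

### Previous results

Hu and Wu [HW] studied the two-dimensional problem coupled to a nematic director. They proved that $u\to0$ and obtained convergence of $\rho$ along subsequences. They noted that the Łojasiewicz–Simon method seems not to apply, and that different subsequences might have different limits [HW, Remark 4.1]. Their subsequential convergence is stated in the strong topology. The proof assumes that weak limits preserve the $L^q$ norm, so it establishes weak convergence only.

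For the two-dimensional Boussinesq system, Doering, Wu, Zhao and Zheng [DWZZ] proved velocity decay and asymptotic hydrostatic balance for large data. See [KMZ, BCN, AJ] for other boundary conditions and refinements.

The strongest large-data result I know for (1.1) is due to Jiang and Wang [JW, Theorems 1.4 and 1.5]. For two-dimensional strong solutions, they show that the weak limit points of $\rho(t)$ form a compact connected set of hydrostatic states of equal energy. They also give conditional criteria for convergence.

Convergence of the whole trajectory is known for small regular perturbations of stable stratifications; see for example [E, DGL, P]. For large data, Sobolev norms of the density can grow without bound [KPY]. To my knowledge, neither uniqueness of the limit nor its generic stability was known for large data.

### Setting

Let $n\in\{2,3\}$. We work in one of two settings:

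- $\Omega\subset\mathbb R^n$ is a bounded Lipschitz domain and $\phi\in C^1(\Omega)\cap H^2(\Omega)$.
- $\Omega=\mathbb T^{n-1}\times(0,1)$ is the periodic channel and $\phi=-x_n$.

Let $\mathcal V$ be the space of smooth, compactly supported, divergence-free fields. Let $H$ and $V$ be its closures in $L^2$ and $H^1_0$. We write $\|\cdot\|_q$ for the $L^q$ norm, $\|\cdot\|=\|\cdot\|_2$ and $\|u\|_V=\|\nabla u\|$. The viscosity $\mu(t,x)$ is measurable and lies between two positive constants. In particular, it may be a function of $\rho$.

A *weak solution* is a pair $0\le\rho\in L^\infty((0,\infty)\times\Omega)$, $u\in L^2_{\rm loc}([0,\infty);V)$ that satisfies the continuity equation against $C^\infty(\overline\Omega)$, the momentum equation against $\mathcal V$, and, for some finite $E_0$ and almost every $t$,
$$
\tfrac12\int\rho|u|^2(t)+\int_0^t\!\!\int2\mu|Du|^2\le E_0+\int_0^t\Big(\int\rho u\cdot\nabla\phi+\langle f,u\rangle\Big).\tag{1.2}
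$$
For the existence theory see [L, Chapter 2]. We always use the weak-* continuous representative of $t\mapsto\rho(t)$.

Call $s$ a *separating level* if it is a regular value of $\phi$ and each connected component of $\{\phi=s\}$ disconnects $\Omega$. Our geometric condition is:

**(H)** There is a Borel set $\Sigma$ of separating levels such that $\phi(x)\in\Sigma$ for almost every $x\in\Omega$.

Suppose that $\nabla\phi\ne0$ almost everywhere, and that $\phi\in C^3(\Omega)$ if $n=3$. Then almost every level is regular, by Sard's theorem for $n=3$ and by its $W^{2,1}$ version [BKK] for $n=2$. Consequently (H) holds in either of the following cases.

- Almost every level set is connected or empty.
- $H_1(\Omega;\mathbb R)=0$. Indeed, a non-separating component would have intersection number one with some loop.

For gravity this includes all simply connected domains, all vertical cylinders and the channel.

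### Results

**Theorem 1 (convergence).** *Let $f\in L^2(0,\infty;V')$, and let $(\rho,u)$ be any weak solution of (1.1). For every Borel set $\Sigma$ of separating levels, $\rho(t)$ converges weakly-\* in $L^\infty(\phi^{-1}(\Sigma))$ as $t\to\infty$. Under (H), the following hold.*

1. *There is a hydrostatic $\rho_\infty$ such that $\rho(t)\to\rho_\infty$ weakly-\* in $L^\infty(\Omega)$, and hence strongly in $H^{-s}$ for all $s>0$.*
2. *If $H_1(\Omega;\mathbb R)=0$ or $\Omega$ is the channel, then for all $t\ge0$ and all $g$ with $g'\in C^2_b(\mathbb R)$,*
$$
\Big|\int(\rho(t)-\rho_\infty)\,g(\phi)\Big|\le C\|g'\|_{C^2}\int_t^\infty\big(\|\nabla u\|^2+\|f\|_{V'}^2\big),\tag{1.3}
$$
*with $C$ independent of $t$ and $g$.*
3. *Either $\rho(t)\to\rho_\infty$ in $L^q$ for all $q<\infty$, or $\|\rho(t)-\rho_\infty\|$ has a positive limit and $\|\rho(t)\|_{H^s}\to\infty$ for all $s>0$.*

Section 5 proves the convergence statement for the liquid crystal system of [HW] and for the Boussinesq, Stokes–transport and porous media equations.

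For the second theorem let $n=2$, let $\Omega$ be smooth, and let $\phi\in C^\infty(\overline\Omega)$. For $\nu>0$ and $\beta\in\{0,1\}$, put $\alpha=1-\beta+\beta\rho$ and consider
$$
\rho_t+u\cdot\nabla\rho=0,\qquad \alpha(u_t+u\cdot\nabla u)-\nu\Delta u+\nabla p=\rho\nabla\phi,\qquad u(t)\in V.\tag{1.4}
$$
This is the inhomogeneous Navier–Stokes system if $\beta=1$, and the Boussinesq system if $\beta=0$. Fix $1\le k\le\infty$ and take data in the Baire space
$$
\mathcal X=\{\rho_0\in C^k(\overline\Omega):\min\rho_0>0\}\times(H^2\cap V).
$$
A hydrostatic density is *stably stratified* if it is a nondecreasing function of $\phi$ near every point where $\nabla\phi\neq0$.

**Theorem 2 (generic stable stratification).** *Assume (H). For all data outside a meagre subset of $\mathcal X$, the density in (1.4) converges weakly-\* to a stably stratified hydrostatic state.*

For gravity in a smooth convex domain or in the channel, the generic limit is therefore a nonincreasing function of height. Whenever the convergence is strong, this function is the decreasing rearrangement of $\rho_0$. An exceptional set is necessary, since unstable stratifications are steady solutions.

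**What is not proved.** I do not exclude the second alternative in Theorem 1(3) when $f=0$. Nor do I prove convergence of the nematic director when its equilibria form a continuum. Section 7 shows that, in the forced class of Theorem 1, weak convergence cannot be improved to strong convergence and (H) cannot be dropped.

### The idea

The flux of mass across level sets of $\phi$ looks linear in $u$, but the momentum equation makes it quadratic. Take the planar Stokes system $-\Delta u+\nabla p=\rho\nabla\phi$ with $u=\nabla^\perp\psi$ and $\psi\in H_0^2$. Since $\nabla\phi\cdot\nabla^\perp\phi=0$,
$$
\frac d{dt}\int\rho\,g(\phi)=\int\rho\nabla\phi\cdot\nabla^\perp\big(g'(\phi)\psi\big)=\int\nabla u:\nabla\nabla^\perp\big(g'(\phi)\psi\big)=O(\|\nabla u\|^2).
$$
The right side is integrable in time. Sections 2–4 extend this observation to general geometry and to weak solutions with inertia.

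Once the limit is known to exist, a solution with an unstable limit must remain forever in a small weak neighbourhood of it. Section 6 shows that this is exceptional, although weak closeness gives no control of the small scales of $\rho$.

## 2. A divergence-free test field

A *box* is an open set $Q\Subset\Omega$ that is mapped onto $(-1,1)^{n-1}\times I_Q$, with $I_Q$ an interval, by a $C^1$ diffeomorphism defined near $\overline Q$ whose last component is $\phi$. Every point with $\nabla\phi\ne0$ lies in arbitrarily small boxes. In particular, the preimage of a null set of levels meets $\{\nabla\phi\ne0\}$ in a null set.

Let $S$ be a component of a regular level set $\{\phi=s\}$. Since $S$ is connected, the upper halves $Q\cap\{\phi>s\}$ of all boxes meeting $S$ lie in one component of $\Omega\setminus S$. The same holds for the lower halves. Every component of $\Omega\setminus S$ has a boundary point on $S$. Hence **$S$ disconnects $\Omega$ exactly when its two sides lie in different components of $\Omega\setminus S$.**

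Suppose first that $\Omega\subset\mathbb R^n$. Call a bounded open interval $J$ *admissible* if $H_1(\Omega;\mathbb R)$ is generated by cycles disjoint from $\phi^{-1}(\overline J)$. Subintervals of admissible intervals are admissible.

**Lemma 3.** *Almost every separating level lies in an admissible interval.*

*Proof.* Fix finitely many smooth loops that generate $H_1(\Omega;\mathbb R)$. By the one-dimensional Sard theorem, we may assume that each of them crosses $\{\phi=s\}$ transversally, and hence finitely often.

Let $\gamma$ be one of these loops. It crosses each component $S$ of the level set equally often upwards and downwards, because $S$ separates. Pair the crossings on each $S$, and join each downward crossing to its partner by a path in $S$. Let $\sigma$ be the sum of these paths.

Write $\gamma^\pm$ for the parts of $\gamma$ in $\{\pm(\phi-s)\ge0\}$. Then $\gamma$ is the sum of the two cycles $\gamma^++\sigma$ and $\gamma^--\sigma$. Choose a smooth compactly supported field $X$ with $X\cdot\nabla\phi>0$ where these cycles meet $\{\phi=s\}$. A short flow along $\pm X$ moves them into $\{\pm(\phi-s)>0\}$. By compactness they then avoid all levels close to $s$. ∎

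Call $h$ a *level function* if
$$
h=\mathbf 1_W\,g(\phi),
$$
where $J$ is admissible, $W$ is a component of $\phi^{-1}(J)$, and $g\in C_c^\infty(J)$. Locally in $\Omega$, $h$ equals either $g(\phi)$ or $0$. Since $\nabla\phi\in L^4$, we have $h\in H^2(\Omega)$.

If $H_1(\Omega;\mathbb R)=0$, we also allow $W=\Omega$ and any $g$ with $g'\in C_b^2$. In the channel we use only these last functions.

**Lemma 4.** *For each level function $h$ there is a bounded linear map $\mathcal T:V\to V$ such that*
$$
\mathcal Tu\cdot\nabla\phi=u\cdot\nabla h\quad\text{a.e., for all }u\in V.\tag{2.1}
$$
*If $H_1(\Omega;\mathbb R)=0$ or $\Omega$ is the channel, and $h=g(\phi)$, then $\|\mathcal T\|\le C\|g'\|_{C^2}$.*

*Proof.* Put $a=\mathbf 1_Wg'(\phi)\in H^2(\Omega)$. Then $\nabla h=a\nabla\phi$, and $\nabla a$ is parallel to $\nabla\phi$.

In the channel, $u_n$ has zero horizontal mean. Writing $\nabla'$ and $\Delta'$ for the horizontal operators, take
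$$
\mathcal Tu=au-(\partial_na)\,\big(\nabla'(\Delta')^{-1}u_n,\,0\big).
$$
This field is divergence free, belongs to $H^1_0$, and satisfies (2.1) and the stated bound.

Now let $\Omega\subset\mathbb R^n$. Let $\mathcal A$ be the space of antisymmetric matrix fields with entries in $H_0^2(\Omega)$, and set $(\operatorname{div}\Psi)_i=\sum_j\partial_j\Psi_{ij}$. By [CM, Theorem 1.1], applied to $(n-1)$-forms, $\operatorname{div}\mathcal A$ has finite codimension in $V$. Being the range of a bounded operator, it is therefore closed.

Choose polygonal cycles $\gamma_1,\dots,\gamma_N$ that generate $H_1(\Omega;\mathbb R)$ and avoid $\phi^{-1}(\overline J)$. If $H_1=0$, take none. With a mollifier $\eta$ of small support, put
$$
z_j(x)=\oint_{\gamma_j}\eta(x-y)\,dy .
$$
Then $z_j\in\mathcal V$ and $az_j=0$.

We claim that $V=\operatorname{div}\mathcal A+\operatorname{span}\{z_j\}$. The right side is closed. Suppose $\omega\in H^{-1}(\Omega)^n$ annihilates it. Then $\omega$ is curl free, so de Rham's theorem gives $\omega=\omega_0+\nabla q$ with $\omega_0$ smooth and closed. Moreover,
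$$
\oint_{\gamma_j}\omega_0=\langle\omega,z_j\rangle=0.
$$
Thus $\omega$ is a gradient and annihilates $V$. This proves the claim.

By the open mapping theorem, $u=\operatorname{div}\Psi+\sum c_jz_j$, where $\Psi$ and $c_j$ depend linearly and boundedly on $u$. Define
$$
\mathcal Tu=\operatorname{div}(a\Psi).
$$
Since $H^2$ is an algebra for $n\le3$, we have $a\Psi\in\mathcal A$ and $\|\mathcal Tu\|_V\le C\|a\|_{H^2}\|u\|_V$. Finally,
$$
\mathcal Tu\cdot\nabla\phi=a\,u\cdot\nabla\phi+\nabla\phi\cdot\Psi\nabla a,
$$
and the last term vanishes by antisymmetry. ∎

## 3. Convergence of the moments

We use only the following two properties of the equations.

**(A1)** $\rho\in L^\infty((0,\infty)\times\Omega)$, $u\in L^2(0,\infty;V)$, and $\frac d{dt}\int\rho\zeta=\int\rho u\cdot\nabla\zeta$ for all $\zeta\in C^\infty(\overline\Omega)$.

**(A2)** $\partial_tm=\rho\nabla\phi+F+G$ as $V'$-valued distributions, for some $m,F\in L^2(0,\infty;V')$ and $G\in L^1(0,\infty;V')$.

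Put $Y=W^{1,4/3}(\Omega)$. Hölder's inequality and $H^1\subset L^4$ give
$$
\|v\cdot w\|_Y\le C\|v\|_{H^1}\|w\|_{H^1}.\tag{3.1}
$$
By density, (A1) holds for $\zeta\in Y$, and $\rho\in H^1_{\rm loc}([0,\infty);Y')$. By (A2), $m$ is locally absolutely continuous in $V'$. It is also bounded, because
$$
\|m(t)\|_{V'}\le\int_t^{t+1}\big(\|m\|_{V'}+\|m'\|_{V'}\big).
$$

**Proposition 5.** *Assume (A1) and (A2). For every level function $h$, the limit $L_h=\lim_{t\to\infty}\int\rho(t)h$ exists, and*
$$
\Big|L_h-\int\rho(t)h\Big|\le C\big(\|\mathcal T\|+\|\rho\|_\infty\|\nabla h\|_{H^1}\big)\,\varepsilon(t),\tag{3.2}
$$
*where*
$$
\varepsilon(t)=\int_t^\infty\big(\|u\|_V^2+\|m\|_{V'}^2+\|F\|_{V'}^2\big)+\Big(\int_t^\infty\|G\|_{V'}\Big)^2 .
$$
*Moreover, every weak-\* limit point of $\rho(t)$ is hydrostatic.*

*Proof.* A weak solution may lack the time regularity needed to test (A2) with $\mathcal Tu$, so we average in time. Fix $t_0\ge0$ and solve
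$$
U'+U=u,\qquad U(t_0)=0.
$$
Taking the squared $V$ norm and integrating gives
$$
\|U(t)\|_V^2+\int_{t_0}^t\big(\|U\|_V^2+\|U'\|_V^2\big)=\int_{t_0}^t\|u\|_V^2\le\varepsilon(t_0).\tag{3.3}
$$
Thus $U\in H^1(t_0,\infty;V)$, and $U(t)\to0$ in $V$.

By (3.1), $U\cdot\nabla h\in H^1(t_0,\infty;Y)$. The product rule and (A1) give
$$
\int\rho\,U'\cdot\nabla h=\frac d{dt}\int\rho\,U\cdot\nabla h-\int\rho u\cdot\nabla(U\cdot\nabla h).
$$
By (2.1) and (A2),
$$
\int\rho\,U\cdot\nabla h=\langle\rho\nabla\phi,\mathcal TU\rangle=\frac d{dt}\langle m,\mathcal TU\rangle-\langle m,\mathcal TU'\rangle-\langle F+G,\mathcal TU\rangle .
$$
The two left sides add up to $\frac d{dt}\int\rho h$. Hence
$$
\begin{aligned}
&\frac d{dt}\Big[\int\rho h-\int\rho\,U\cdot\nabla h-\langle m,\mathcal TU\rangle\Big]\\
&\qquad=-\int\rho u\cdot\nabla(U\cdot\nabla h)-\langle m,\mathcal TU'\rangle-\langle F+G,\mathcal TU\rangle .
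\end{aligned}\tag{3.4}
$$
The first term on the right is bounded by $C\|\rho\|_\infty\|\nabla h\|_{H^1}\|u\|_V\|U\|_V$. By (3.3) and the Cauchy–Schwarz inequality, the $L^1(t_0,\infty)$ norm of the whole right side is bounded by the right side of (3.2) at $t_0$. The two correction terms in the bracket vanish at $t_0$ and tend to zero at infinity. This proves that $L_h$ exists and satisfies (3.2).

For the last assertion, fix $w\in\mathcal V$ and put $y(t)=\int\rho\nabla\phi\cdot w$. By (A1), $y'\in L^2(0,\infty)$. Take $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. By (A2),
$$
\int\chi(s-t)y(s)\,ds=-\int\big(\chi'(s-t)\langle m,w\rangle+\chi(s-t)\langle F+G,w\rangle\big)\,ds\longrightarrow0
$$
as $t\to\infty$. Since $y'\in L^2$, it follows that $y(t)\to0$. For every limit point $\rho_*$, the field $\rho_*\nabla\phi$ therefore annihilates $\mathcal V$, and so is a gradient. ∎

## 4. The moments determine the limit

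Let $r\in L^\infty$ satisfy $r\nabla\phi=\nabla p$. In a box $Q$, the derivatives of $p$ along level sets vanish. Hence
$$
p=P_Q(\phi),\qquad r=P_Q'(\phi)\quad\text{a.e. in }Q,
$$
with $P_Q$ Lipschitz. In particular, $p$ has a continuous representative on $\{\nabla\phi\ne0\}$, which is constant on each component of a regular level set.

**Lemma 6.** *Let $r$ be hydrostatic, $Q$ a box, and $\Sigma$ a Borel set of separating levels. Suppose that $\int_Wr\,g(\phi)=0$ for every open interval $J\subset I_Q$, every component $W$ of $\phi^{-1}(J)$, and every $g\in C_c^\infty(J)$. Then $r=0$ almost everywhere on $Q\cap\phi^{-1}(\Sigma)$.*

*Proof.* The hypothesis says that the push-forward of $r\mathbf 1_W\,dx$ under $\phi$ vanishes. It therefore holds for all bounded Borel $g$.

For each $j$, divide $I_Q$ into $2^j$ equal open intervals. Remove the countably many division points from $\Sigma$. For each interval $J$ of the $j$th division, let $W(J)$ be the component of $\phi^{-1}(J)$ that contains $Q\cap\phi^{-1}(J)$. Let $W_j$ be the union of these components.

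The sets $W_j$ decrease, and
$$
Z=\phi^{-1}(\Sigma)\cap\bigcap_jW_j
$$
contains $Q\cap\phi^{-1}(\Sigma)$. Taking $g=P_Q'\mathbf 1_\Sigma$ and letting $j\to\infty$ gives $\int_Zr\,P_Q'(\phi)=0$. It suffices to show that $r=P_Q'(\phi)$ almost everywhere on $Z$, since then $\int_Zr^2=0$.

Cover $Z$ by countably many boxes. Let $\tilde Q$ be one of them, and put $E=\phi(\tilde Q\cap Z)$. Suppose that $s_1<s<s_2$ all belong to $E$. Choose $j$ so large that the intervals $J_1\ni s_1$ and $J_2\ni s_2$ of the $j$th division do not contain $s$. Both $W(J_1)$ and $W(J_2)$ meet $\tilde Q$.

Let $S$ be the component of $\{\phi=s\}$ that meets $Q$. If $S$ did not meet $\tilde Q$, then
$$
W(J_1)\cup\tilde Q\cup W(J_2)
$$
would be a connected subset of $\Omega\setminus S$ meeting both halves of $Q$. This is impossible, because $s$ is separating. Hence $S$ meets $\tilde Q$, and $P_Q(s)=P_{\tilde Q}(s)$.

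Thus $P_Q=P_{\tilde Q}$ on $E$, except possibly at two points. Two Lipschitz functions have equal derivatives almost everywhere on the set where they agree. So $r=P_{\tilde Q}'(\phi)=P_Q'(\phi)$ almost everywhere on $\tilde Q\cap Z$. ∎

**Theorem 7.** *Assume (A1) and (A2). For every Borel set $\Sigma$ of separating levels, $\rho(t)$ converges weakly-\* on $\phi^{-1}(\Sigma)$. Under (H), it converges on $\Omega$ to a hydrostatic state.*

*Proof.* Let $r$ be the difference of two weak-* limit points. By Proposition 5, $r$ is hydrostatic and $\int rh=0$ for every level function $h$.

In the channel, $r$ depends only on $x_n$, so $r=0$. Otherwise, by Lemma 3, almost all of $\phi^{-1}(\Sigma)$ is covered by countably many boxes $Q$ with $I_Q$ admissible. Lemma 6 gives $r=0$ on $\phi^{-1}(\Sigma)$. Weak-* compactness completes the proof. ∎

**Proof of Theorem 1.** The work of the potential force is bounded, since
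$$
\int_0^t\!\!\int\rho u\cdot\nabla\phi=\int(\rho(t)-\rho(0))\phi.
$$
Also $2\|Du\|^2=\|\nabla u\|^2$ on $V$. So (1.2) and Young's inequality give $u\in L^2(0,\infty;V)$, which is (A1).

Property (A2) holds with
$$
m=\rho u,\qquad F=\operatorname{div}(2\mu Du)+f,\qquad G=-\operatorname{div}(\rho u\otimes u),
$$
because $\|G\|_{V'}\le C\|u\|_4^2\le C\|u\|_V^2$. Theorem 7 gives the convergence statements.

Let $D(t)$ be the time integral in (1.3). Then $\varepsilon(t)\le C(1+D(0))D(t)$, so (3.2) gives (1.3).

Finally, the distribution function of $\rho(t)$ is conserved, by the DiPerna–Lions theory [L, Chapter 2]. Hence
$$
\|\rho(t)-\rho_\infty\|^2\to\|\rho(0)\|^2-\|\rho_\infty\|^2.
$$
If this limit is zero, the convergence is strong in every $L^q$ with $q<\infty$. Otherwise no sequence $\rho(t_j)$ with $t_j\to\infty$ is precompact in $L^2$, so no such sequence is bounded in $H^s$. ∎

## 5. Other models

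**Corollary 8.** *Under (H), the density converges weakly-\* to a single hydrostatic state in each of the four cases below.*

**(a) Nematic liquid crystals.** Let $\Omega$ be smooth. The system of [HW] is (1.1) with
$$
f=-\lambda\operatorname{div}(\nabla d\odot\nabla d),\qquad d_t+u\cdot\nabla d=\gamma q,\qquad q=\Delta d-\Phi'(d),
$$
where $\Phi$ is the Ginzburg–Landau potential and $d=d_0\in H^2$ on the boundary. Consider any solution, in dimension two or three, with bounded density, $|d|\le1$, and
$$
\int_0^\infty(\|\nabla u\|^2+\|q\|^2)<\infty.
$$
The solutions of [HW] have these properties [HW, Proposition 3.1].

It suffices to show that $\|f\|_{V'}\le C\|q\|$. The Gagliardo–Nirenberg inequality and elliptic regularity give
$$
\|\nabla d\|_4^2\le C\|d\|_\infty\|d\|_{H^2}\le C(1+\|q\|).
$$
This proves the bound when $\|q\|\ge1$. Modulo a gradient, $f=-\lambda(\nabla d)^Tq$, so we also have $\|f\|_{V'}\le C\|\nabla d\|_4\|q\|$. This proves the bound when $\|q\|\le1$. Theorem 7 now applies.

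For potentials as above that satisfy (H), this answers the question about the density in [HW, Remark 4.1(2)].

**(b) Boussinesq.** For Leray–Hopf solutions with bounded $\rho$, in dimension two or three, the energy inequality gives (A1) as before. Take $m=u$, $F=\nu\Delta u$ and $G=-\operatorname{div}(u\otimes u)$.

**(c) Stokes–transport.** Here $-\Delta u+\nabla p=\rho\nabla\phi$ with $u\in V$. Every weak solution with bounded $\rho$ satisfies $\|\nabla u\|^2=\frac d{dt}\int\rho\phi$, which gives (A1). Take $m=G=0$ and $F=\Delta u$.

**(d) Porous media.** Here $u+\nabla p=\rho\nabla\phi$ with $u\in H$, and we also assume $\nabla\phi\in L^\infty$. Every global weak solution with bounded $\rho$ satisfies $\|u\|^2=\frac d{dt}\int\rho\phi$. Hence $u\in L^2(0,\infty;H)$.

The proof of Lemma 4 works with $(H,H_0^1)$ in place of $(V,H^2_0)$. Indeed, [CM, Theorem 1.1] holds at every Sobolev index, and $a\in W^{1,\infty}$. Therefore
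$$
\frac d{dt}\int\rho h=\int u\cdot\mathcal Tu\in L^1(0,\infty).
$$
For $w\in\mathcal V$, the function $y=\int\rho\nabla\phi\cdot w=\int u\cdot w$ belongs to $H^1(0,\infty)$, so it tends to zero. The moments thus converge and all limit points are hydrostatic. The proof of Theorem 7 applies unchanged. ∎

## 6. Proof of Theorem 2

The scheme is the classical one for showing that generic orbits avoid saddles; compare [H, Chapter 6] and, for non-isolated equilibria, [PP]. The main step is Lemma 10, which needs only weak closeness of the densities to the equilibrium. We write $\nu=1$; its value plays no role.

### 6.1 Known bounds

Put $\dot u=u_t+u\cdot\nabla u$ and
$$
e(t)=\|\nabla u\|_\infty^2+\beta\|\dot u\|_{H^1}^2.
$$
Each datum in $\mathcal X$ has a unique global strong solution, with the following properties.

**(B1)** On bounded time intervals, $u\in H^1_tL^2\cap L^2_tH^2$, and $\|\nabla\rho\|_\infty$ and $\int e\,dt$ are bounded locally uniformly in the data.

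**(B2)** $\sup_t\|u(t)\|<\infty$, and $\int_t^{t+1}e\to0$ as $t\to\infty$.

For $\beta=1$, [JW, Theorem 1.1] gives
$$
\sup_t\|u\|_{H^2}^2+\int_0^\infty\big(\|\nabla u\|^2+\|u_t\|_{H^1}^2\big)\le C_0,
$$
locally uniformly in the data. Stokes regularity then bounds $\int_t^{t+1}\|u\|_{W^{2,4}}^2$ uniformly in $t$.

For $\beta=0$, $u$ solves the planar Navier–Stokes equations with a bounded force. The same $W^{2,4}$ bound follows from the classical $H^1$ estimate and maximal regularity [GS].

In both cases, interpolation with $\nabla u\in L^2(0,\infty;L^2)$ gives $\int_t^{t+1}\|\nabla u\|_\infty^2\to0$. The remaining assertions follow from
$$
\|u\cdot\nabla u\|_{H^1}\le C\|\nabla u\|_\infty\|u\|_{H^2},\qquad \|\nabla\rho(t)\|_\infty\le\|\nabla\rho_0\|_\infty\exp\int_0^t\|\nabla u\|_\infty .
$$

### 6.2 A growing mode

Fix $K\ge1$ and a hydrostatic $\rho_*$ with $1/K\le\rho_*\le K$ that is not stably stratified. Let $\alpha_*=1-\beta+\beta\rho_*$. Define $M,A,B:V\to V'$ by
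$$
\langle Mv,w\rangle=\int\alpha_*v\cdot w,\qquad\langle Av,w\rangle=\int\nabla v:\nabla w,\qquad\langle Bv,w\rangle=\int\rho_*\,v\cdot\nabla(w\cdot\nabla\phi).
$$
The operators $M$ and $B$ are compact. The operator $B$ is symmetric: for $v,w\in\mathcal V$,
$$
\langle Bv,w\rangle-\langle Bw,v\rangle=\int\rho_*\nabla\phi\cdot(v\cdot\nabla w-w\cdot\nabla v)=0,
$$
because the bracket belongs to $\mathcal V$. Put $L(z)=z^2M+zA-B$.

**Lemma 9.** *There are $0<\gamma<\lambda$ and $0\ne w_*\in V$ such that $L(\lambda)w_*=0$ and $L(z)$ is invertible whenever $\operatorname{Re}z=\gamma$.*

*Proof.* We first show that $\langle Bw,w\rangle>0$ for some $w$. Suppose not. Let $x_0$ be a regular point of $\phi$, and write $\rho_*=R(\phi)$ in a box $Q\ni x_0$. Choose $\psi\in C_c^\infty(Q)$ with $\nabla^\perp\psi\cdot\nabla\phi\ne0$ at $x_0$. For smooth $a$ and $w=\nabla^\perp(a(\phi)\psi)$, the coarea formula gives
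$$
\langle Bw,w\rangle=-\langle R',a^2c\rangle,\qquad c(s)=\int_{\{\phi=s\}}\frac{(\nabla^\perp\psi\cdot\nabla\phi)^2}{|\nabla\phi|}.
$$
The function $c$ is smooth and positive near $\phi(x_0)$. Every nonnegative test function supported there is a $C_c^\infty$ limit of functions $a^2c$. Hence $R'\ge0$ near $\phi(x_0)$. Since $x_0$ was arbitrary, $\rho_*$ is stably stratified, a contradiction.

For real $z>0$, the form $L(z)$ increases with $z$. It is coercive for large $z$ and fails to be nonnegative for small $z$. Let $\lambda>0$ be the least $z$ for which it is nonnegative. If $L(\lambda)$ were invertible, it would be coercive, contradicting minimality. Since $L(z)$ is Fredholm of index zero for $\operatorname{Re}z>0$, the operator $L(\lambda)$ has a nontrivial kernel.

For complex $z$,
$$
\operatorname{Im}\langle L(z)w,\bar w\rangle=\operatorname{Im}z\,\big(2\operatorname{Re}z\,\langle Mw,\bar w\rangle+\|\nabla w\|^2\big).
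$$
So $L(z)$ is invertible at every nonreal point of the right half-plane. By the analytic Fredholm theorem, the exceptional points in $(0,\infty)$ are isolated. Choose $\gamma\in(0,\lambda)$ outside them. ∎

### 6.3 Two solutions trapped near $\rho_*$

Let $(\rho^1,u^1)$ and $(\rho^2,u^2)$ be solutions with densities in $[1/K,K]$. Their difference $\delta=\rho^1-\rho^2$, $v=u^1-u^2$ solves the linear system
$$
\begin{aligned}
\delta_t+u^1\cdot\nabla\delta+\operatorname{div}(\rho^2v)&=0,\\
\alpha^1(v_t+u^1\cdot\nabla v)-\Delta v+\nabla q&=\delta(\nabla\phi-\beta\dot u^2)-\alpha^1v\cdot\nabla u^2 .
\end{aligned}\tag{6.1}
$$
As in [JW, Proposition 1.2], we measure $\delta$ in a negative norm. Put
$$
e=e^1+e^2,\qquad b=\|\delta\|_{Y'},\qquad N=b+\|v\|.
$$
Testing the first equation with a function transported by $u^1$ gives, for $s\le t$,
$$
b(t)\le\exp\Big(C\int_s^t\sqrt e\Big)\Big(b(s)+C\int_s^t\|v\|_4\Big).\tag{6.2}
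$$
Testing the second with $v$ and using (3.1) gives
$$
\frac d{dt}\int\alpha^1|v|^2+\|\nabla v\|^2\le C(1+e)(b^2+\|v\|^2).
$$
If $\int_s^{s+1}e\le1$, we insert (6.2) and apply Gronwall's inequality to obtain
$$
\sup_{[s,s+1]}N^2+\int_s^{s+1}\|\nabla v\|^2\le CN(s)^2.\tag{6.3}
$$

Say that a solution is *$\eta$-trapped after time $T$* if $1/K\le\rho\le K$ and
$$
\|\rho(t)-\rho_*\|_{Y'}\le\eta,\qquad\int_t^{t+1}e\le\eta\qquad\text{for all }t\ge T.
$$
On bounded subsets of $L^\infty$, the $Y'$ norm induces the weak-* topology.

**Lemma 10.** *For every $\kappa>0$ there is $\eta>0$ such that any two solutions that are $\eta$-trapped after time $T$ satisfy, at time $T$,*
$$
\Big|\int\delta\,w_*\cdot\nabla\phi+\lambda\int\alpha^1v\cdot w_*\Big|\le\kappa\big(\|\delta\|_{Y'}+\|v\|\big).\tag{6.4}
$$

*Proof.* Suppose that (6.4) fails for a sequence of pairs with $\eta_j\to0$. Shift time so that $T=0$, and rescale $(\delta_j,v_j)$ so that $N_j(0)=1$.

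*Step 1: compactness.* Consider any time translates and scalar multiples of $(\delta_j,v_j)$ for which $N_j$ is bounded on a compact interval $I$. By (6.3), $v_j$ is bounded in $L^2(I;V)$. By (6.1) and (3.1), $m_j=\alpha^1_jv_j$ satisfies
$$
\|\partial_tm_j\|_{V'}\le C\big(\|\nabla v_j\|+(1+\sqrt{e_j})N_j\big).
$$
Also, $m_j$ is bounded in $L^\infty(I;L^2)$. Along a subsequence, therefore, $v_j\rightharpoonup v$ in $L^2(I;V)$ and $m_j\to m$ in $C(I;V')$.

Again by (3.1),
$$
\|m_j-Mv_j\|_{V'}\le C\eta_j\|v_j\|_V.
$$
Hence $m=Mv$, and $Mv_j\to Mv$ in $L^2(I;V')$. Pairing with $v_j-v$ shows that $v_j\to v$ in $L^2(I;L^2)$. By interpolation, the convergence also holds in $L^2(I;L^4)$.

For smooth $\zeta$, the functions $\int\delta_j\zeta$ are equicontinuous in time. We may thus assume that $\delta_j(t)\rightharpoonup\delta(t)$ in $Y'$ for every $t\in I$.

In the weak form of (6.1), all terms containing $u^1_j$, $\nabla u_j^2$ or $\beta\dot u_j^2$ are $O(\sqrt{e_j}N_j)$ and vanish in the limit. We obtain
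$$
\frac d{dt}\langle\delta,\zeta\rangle=\int\rho_*v\cdot\nabla\zeta,\qquad\frac d{dt}\langle Mv,w\rangle+\langle Av,w\rangle=\langle\delta,w\cdot\nabla\phi\rangle\tag{6.5}
$$
for all $\zeta\in Y$ and $w\in V$. In particular, $L(\partial_t)v=0$.

*Step 2: the numbers $\Gamma_j=\sup_{t\ge0}\exp(-\gamma t)N_j(t)$ are bounded.* Each $\Gamma_j$ is finite by (B2). Suppose that $\Gamma_j\to\infty$ along a subsequence. Choose $t_j$ with $\exp(-\gamma t_j)N_j(t_j)\ge\Gamma_j/2$. By (6.3), $t_j\to\infty$.

Translate $t_j$ to zero and divide by $N_j(t_j)$. The new sequence satisfies
$$
N_j(0)=1,\qquad N_j(t)\le2\exp(\gamma t)\quad\text{for }t\ge-t_j.
$$
Step 1 gives a limit $v$ defined on all of $\mathbb R$. By (6.3), $\tilde v=\exp(-\gamma t)v$ is bounded in $L^2(s,s+1;V)$ uniformly in $s$. It solves $L(\gamma+\partial_t)\tilde v=0$.

Let $\chi\in C_c^\infty(\mathbb R)$. By Lemma 9, the inverse Fourier transform of $\chi(\tau)L(\gamma+i\tau)^{-1}$ is an operator-valued Schwartz function. Convolving it with the equation gives $\check\chi*\tilde v=0$. Since $\chi$ is arbitrary, $v=0$.

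Thus $v_j\to0$ in $L^2_{\rm loc}(\mathbb R;L^4)$. By (6.2), for every $s<-1$,
$$
\limsup_j\,\sup_{[-1,0]}b_j\le2\exp(\gamma s).
$$
Hence $b_j\to0$ uniformly on $[-1,0]$. There are therefore times $s_j\in[-1,0]$ with $N_j(s_j)\to0$. By (6.3), $N_j(0)\to0$, a contradiction.

*Step 3: conclusion.* Apply Step 1 to the original sequence on $[0,\infty)$. By Step 2, the function
$$
\ell(t)=\langle\delta(t),w_*\cdot\nabla\phi\rangle+\lambda\langle m(t),w_*\rangle
$$
is $O(\exp(\gamma t))$. By (6.5), the symmetry of the three operators, and $L(\lambda)w_*=0$,
$$
\ell'=\langle(B-\lambda A)v,w_*\rangle+\lambda\langle\delta,w_*\cdot\nabla\phi\rangle=\lambda\ell .
$$
Since $\lambda>\gamma$, we get $\ell(0)=0$. But $|\ell(0)|$ is the limit of the left sides of (6.4), which all exceed $\kappa$. ∎

### 6.4 The linearized flow has dense range

**Lemma 11.** *Fix $T>0$. The time-$T$ solution map is continuous from $\mathcal X$ to $L^4\times V$. At every datum, it has directional derivatives in $Y'\times H$ along all directions in $C^\infty(\overline\Omega)\times\mathcal V$. These derivatives form a dense subspace of $L^2\times H$.*

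*Proof.* By (B1), the first equation of (6.1) gives $\frac d{dt}\|\delta\|_4\le C\|v\|_4$. Testing the second with $v_t$ gives
$$
\frac d{dt}\|\nabla v\|^2+c\|v_t\|^2\le C(1+e)\big(\|\nabla v\|^2+\|\delta\|_4^2\big).
$$
Hence
$$
\sup_{[0,T]}\big(\|\delta\|_4^2+\|\nabla v\|^2\big)+\int_0^T\|v_t\|^2\le C\big(\|\delta(0)\|_4^2+\|\nabla v(0)\|^2\big).\tag{6.6}
$$
This proves continuity.

Keep $(\rho^2,u^2)=(\rho,u)$ fixed, and perturb the datum of $(\rho^1,u^1)$ in a fixed direction. The difference quotients are bounded by (6.6). Their weak limits solve (6.1) with both solutions equal to $(\rho,u)$, which is the linearized system. Its solutions are unique, by the same estimate. The embedding $L^4\times V\subset Y'\times H$ is compact, so the quotients converge strongly at time $T$.

It remains to prove density. Put $D_t=\partial_t+u\cdot\nabla$. With respect to the product $\int(\delta\sigma+\alpha v\cdot w)$, the adjoint of the linearized system is
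$$
D_t\sigma=-(\nabla\phi-\beta\dot u)\cdot w,\qquad\alpha D_tw+\Delta w+\nabla\pi=\sigma\nabla\rho+\alpha\sum_iw_i\nabla u_i .
$$
For final data in $L^2\times H$, this system is solved backwards in the standard way, using characteristics for $\sigma$ and Galerkin's method for $w$. The solution is continuous in $L^2\times H$. Away from $t=T$, it satisfies $w\in H^1_tL^2\cap L^2_t(H^2\cap V)$.

Suppose the final datum is orthogonal to all the directional derivatives. Then $(\sigma,w)$ vanishes at $t=0$. We show that it vanishes identically, by the Dirichlet quotient method [BT].

Reverse time. The system becomes
$$
\sigma_t-u\cdot\nabla\sigma=r_1,\qquad w_t=y+r_2,\qquad\alpha y=\Delta w+\nabla\pi,
$$
where
$$
\|r_1\|^2+\|r_2\|^2\le C(1+e)\big(\|\sigma\|^2+\|\nabla w\|^2\big).
$$
Put $\mathbf z=(\sigma,w)$, $\mathbf y=(0,y)$ and $\mathbf r=(r_1,r_2)$. Write $(\cdot,\cdot)$ and $|\cdot|$ for the weighted product above and its norm. While $\mathbf z\ne0$, let $\Lambda=\|\nabla w\|^2/|\mathbf z|^2$. Then $(\mathbf y+\Lambda\mathbf z,\mathbf z)=0$, and
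$$
\tfrac12\tfrac d{dt}\|\nabla w\|^2=-(\mathbf y,\mathbf y+\mathbf r),\qquad\tfrac12\tfrac d{dt}|\mathbf z|^2=(\mathbf z,\mathbf y+\mathbf r)+\tfrac12\int\alpha_t|w|^2 .
$$
It follows that
$$
\tfrac12|\mathbf z|^2\Lambda'=-|\mathbf y+\Lambda\mathbf z|^2-(\mathbf y+\Lambda\mathbf z,\mathbf r)-\tfrac12\Lambda\int\alpha_t|w|^2 .
$$
Since $\|\alpha_t\|_\infty\le C\sqrt e$, we obtain
$$
\Lambda'\le C(1+e)(1+\Lambda),\qquad(\log|\mathbf z|^2)'\ge-C(1+e)(1+\Lambda).
$$
If $\mathbf z$ is initially nonzero, start these inequalities at a small positive time. The first keeps $\Lambda$ bounded. The second then prevents $\mathbf z$ from reaching zero. So the final datum was zero, which proves density. ∎

### 6.5 End of the proof

For each integer $K\ge1$, let $\mathcal U_K$ be the set of hydrostatic densities with values in $[1/K,K]$ that are not stably stratified. For $\rho_*\in\mathcal U_K$, take $\eta$ from Lemma 10 with
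$$
\kappa=\frac{\lambda\|w_*\|}{2K}.
$$
Since $Y'$ is separable, countably many of the open balls with centre $\rho_*$ and radius $\eta/2$ cover $\mathcal U_K$. For each of their centres and each integer $T\ge1$, let $\mathcal Z\subset\mathcal X$ be the set of data whose solution is $\eta$-trapped after time $T$.

By Theorem 1 and Corollary 8(b), the density of every solution converges in $Y'$. By (B2), every datum whose limit is not stably stratified therefore lies in one of these countably many sets $\mathcal Z$. It remains to show that each $\mathcal Z$ is nowhere dense.

Inequality (6.4) holds for every pair of data in $\mathcal Z$, and by continuity for every pair in $\overline{\mathcal Z}$. Suppose that $\overline{\mathcal Z}$ has an interior point. Taking difference quotients there and using Lemma 11, we obtain (6.4) for all $(\delta,v)\in L^2\times H$, with a weight $\alpha^1\ge1/K$. The choice $(\delta,v)=(0,w_*)$ gives
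$$
\lambda\|w_*\|^2/K\le\kappa\|w_*\|,
$$
which contradicts the choice of $\kappa$. ∎

## 7. Sharpness of Theorem 1

In each example $\mu=1$, the pair $(\rho,u)$ is smooth and solves the transport equation, and $f\in V'$ is defined by the momentum equation. We check that $f\in L^2(0,\infty;V')$.

**Strong convergence can fail under gravity.** Work in $(\mathbb R/2\pi\mathbb Z)\times(0,1)$, with coordinates $(x,y)$ and $\phi=-y$. Take $0\ne\chi\in C_c^\infty(0,1)$ with $|\chi|\le1$, and $S\in C_c^\infty(0,1)$ with $S(y)=y$ on $\operatorname{supp}\chi$. Put
$$
\tau=(1+t)^{1/3},\qquad u=(\tau'S(y),0),\qquad\rho=2+\chi(y)\cos(x-\tau y).
$$
For $w\in V$, incompressibility shows that $y\mapsto\int\exp(ix)\,w_2\,dx$ has $H^2$ norm at most $C\|w\|_V$. Two integrations by parts in $y$ give $\|\rho\nabla\phi\|_{V'}\le C\tau^{-2}$. Hence $\|f\|_{V'}\le C(1+t)^{-2/3}$. Here $\rho\rightharpoonup2$, while $\|\rho-2\|$ is a positive constant.

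**Weak convergence can fail if the levels do not separate.** In the annulus $1<r<2$, take $\phi=\cos\theta$. Let $\tau=\sin\log(1+t)$ and $\epsilon=\frac14(1+t)^{-1/2}$. Choose a smooth $\chi$ with $\chi(0)=0$ and $\chi=1$ on $[1,\infty)$. Put
$$
\Theta=\tau\,\chi\Big(\frac{r-1}\epsilon\Big)\chi\Big(\frac{2-r}\epsilon\Big),\qquad u=r\,\Theta_t\,\mathbf e_\theta,\qquad\rho=2+\cos2(\theta-\Theta).
$$
Then $\|u\|_V\le C(1+t)^{-1}\epsilon^{-1/2}$ and $\|\dot u\|_\infty\le C(1+t)^{-2}$.

The function $\rho^\flat=2+\cos2(\theta-\tau)$ is hydrostatic, because $\int_0^{2\pi}\rho^\flat\sin\theta\,d\theta=0$. It agrees with $\rho$ outside boundary layers of width $\epsilon$. Poincaré's inequality in these layers gives $\|\rho\nabla\phi\|_{V'}\le C\epsilon^{3/2}$. Thus $\|f\|_{V'}\le C(1+t)^{-3/4}$, and $\rho(t)$ has a continuum of limit points.

**Weak convergence can fail where the potential is flat.** Suppose $\phi$ is constant on a ball. Take $0\ne z\in\mathcal V$ supported in that ball, with flow $X_s$. Take a smooth $\chi$ supported there, with $|\chi|\le1$, that is not invariant under the flow. With $\tau=\sin\log(1+t)$, put
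$$
u=\tau'z,\qquad\rho=2+\chi\circ X_{-\tau}.
$$
Then $\rho\nabla\phi=2\nabla\phi$ and $\|f\|_{V'}\le C(1+t)^{-1}$, but $\rho(t)$ does not converge weakly.

## References

[AJ] M. S. Aydın, P. C. Jayanti, *Fractional regularity, global persistence, and asymptotic properties of the Boussinesq equations on bounded domains*, arXiv:2403.12509.

[BCN] F. Bleitner, E. Carlson, C. Nobili, *Large-time behavior of the 2D thermally non-diffusive Boussinesq equations with Navier-slip boundary conditions*, arXiv:2309.05400.

[BKK] J. Bourgain, M. Korobkov, J. Kristensen, *On the Morse–Sard property and level sets of Sobolev and BV functions*, Rev. Mat. Iberoam. 29 (2013).

[BT] C. Bardos, L. Tartar, *Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines*, Arch. Rational Mech. Anal. 50 (1973).

[CM] M. Costabel, A. McIntosh, *On Bogovskiĭ and regularized Poincaré integral operators for de Rham complexes on Lipschitz domains*, Math. Z. 265 (2010); arXiv:0808.2614.

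[DGL] A.-L. Dalibard, J. Guillod, A. Leblond, *Long-time behavior of the Stokes-transport system in a channel*, Anal. PDE (2025).

[DWZZ] C. R. Doering, J. Wu, K. Zhao, X. Zheng, *Long time behavior of the two-dimensional Boussinesq equations without buoyancy diffusion*, Physica D 376–377 (2018).

[E] T. M. Elgindi, *On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation*, Arch. Ration. Mech. Anal. 225 (2017).

[GS] Y. Giga, H. Sohr, *Abstract $L^p$ estimates for the Cauchy problem with applications to the Navier–Stokes equations in exterior domains*, J. Funct. Anal. 102 (1991).

[H] D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.

[HW] X. Hu, H. Wu, *Long-time dynamics of the nonhomogeneous incompressible flow of nematic liquid crystals*, arXiv:1202.4512.

[JW] S. Jiang, Q. Wang, *Relaxation to hydrostatic equilibria for two-dimensional inhomogeneous incompressible viscous flows under a conservative force*, arXiv:2512.19281.

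[KMZ] I. Kukavica, D. Massatt, M. Ziane, *Asymptotic properties of the Boussinesq equations with Dirichlet boundary conditions*, arXiv:2109.14672.

[KPY] A. Kiselev, J. Park, Y. Yao, *Small scale formation for the 2-dimensional Boussinesq equation*, Anal. PDE (2025).

[L] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 1: Incompressible Models*, Oxford University Press, 1996.

[P] J. Park, *Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure*, Calc. Var. Partial Differential Equations (2025).

[PP] I. Panageas, G. Piliouras, *Gradient descent only converges to minimizers: non-isolated critical points and invariant regions*, ITCS 2017.
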